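\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}

\begin{document}

\title[Continuity of the Lyapunov exponents]{Continuity of the Lyapunov exponents for analytic cocycles over expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that all Lyapunov exponents of an analytic cocycle over an analytic expanding map of a torus vary continuously in the analytic category. The matrices may have any size and may fail to be invertible at some points. No fiber bunching, irreducibility or smallness is assumed. At a gap of the Lyapunov spectrum the modulus of continuity is weak H\"older. The result applies to Jacobi operators generated by the doubling map, at every coupling.
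\end{abstract}

\maketitle

\section{Introduction} \label{sec_intro}

Let $T$ be a real analytic expanding map of $\T^k=\mathbb{R}^k/\mathbb{Z}^k$. Throughout, $\mu$ is either the absolutely continuous invariant probability measure of $T$ or, if $k=1$, the equilibrium state of an arbitrary H\"older potential. The basic example is $Tx=2x$ with Lebesgue measure. A continuous function $B:\T^k\to M_d(\mathbb{C})$ defines a \emph{cocycle} $(x,v)\mapsto(Tx,B(x)v)$, with iterates $B_n(x)=B(T^{n-1}x)\cdots B(x)$. We write
\begin{equation} \label{eq_LE}
L_n(B)=\frac1n\int\log\norm{B_n(x)}\,\ud\mu(x),\qquad L(B)=\lim_{n\to\infty}L_n(B)=\inf_n L_n(B).
\end{equation}
The Lyapunov exponents $\lambda_1(B)\geq\dots\geq\lambda_d(B)$ are determined by $\lambda_1+\dots+\lambda_j=L(\Lambda^jB)$, where $\Lambda^j$ is the exterior power.

Our subject is the dependence of these numbers on $B$. For $\delta>0$, let $\mathcal{C}^\omega_\delta(\T^k,M_d(\mathbb{C}))$ be the space of functions with a bounded holomorphic extension to the strip $\abs{\operatorname{Im}z}<\delta$, and let $\norm{\cdot}_\delta$ be the supremum norm on that strip.

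\begin{definition}
We denote by $\mathcal{D}$ the open set of all $B\in\mathcal{C}^\omega_\delta(\T^k,M_d(\mathbb{C}))$ such that $\det B$ is not identically zero. Zeros of $\det B$ on $\T^k$ are allowed; they are called \emph{singularities} of $B$.
\end{definition}

Our main result is the following.

\begin{theorem} \label{thm_main}
Let $T$ and $\mu$ be as above, and let $d\geq1$ and $\delta>0$.
\begin{itemize}
\item[(i)] The functions $\lambda_1,\dots,\lambda_d$ are continuous on $\mathcal{D}$.
\item[(ii)] Let $A\in\mathcal{D}$, and suppose that $\lambda_j(A)>\lambda_{j+1}(A)$ or that $j=d$. There are $c,C,\tau>0$ such that for all $B,B'$ in a neighborhood of $A$,
\[
\abs{L(\Lambda^jB)-L(\Lambda^jB')}\leq C\exp\Big(-c\,\big\lvert\log\norm{B-B'}_\delta\big\rvert^{\tau}\Big).
\]
\end{itemize}
\end{theorem}

One source of such cocycles is the family of half-line Jacobi operators
\begin{equation} \label{eq_jacobi}
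(H_x\psi)_n=a(T^nx)\psi_{n+1}+\overline{a}(T^{n-1}x)\psi_{n-1}+v(T^nx)\psi_n ,
\end{equation}
with $a\not\equiv0$ and $v$ analytic. The equation $H_x\psi=E\psi$ has transfer matrix $A^E(x)/a(Tx)$, where
\begin{equation} \label{eq_transfer}
A^E(x)=\begin{pmatrix}E-v(Tx)&-\overline{a}(x)\\ a(Tx)&0\end{pmatrix}.
\end{equation}
Zeros of $a$ produce singularities. Even for $a=1$, the matrices $A^E$ are far from conformal once $v$ is large.

Over rotations, continuity in the analytic category is a well developed subject. It goes back to Goldstein and Schlag \cite{GS1} and to Bourgain and Jitomirskaya \cite{BJ}. Jitomirskaya and Marx \cite{JM} treated $2\times2$ cocycles with singularities, and matrices of any size were handled in \cite{AJS,DK1}.

Over chaotic dynamics the picture is different. For independent random matrices with compactly supported law, continuity is due to Bocker and Viana \cite{BV} when $d=2$, and to Avila, Eskin and Viana \cite{AEV} in general. Beyond locally constant cocycles, the available theory rests on \emph{fiber bunching}. This condition asks that $\norm{B}\norm{B^{-1}}$ be dominated by the hyperbolicity of the base, and it yields invariant holonomies.

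Backes, Brown and Butler \cite{BBB} proved continuity for fiber bunched $2\times2$ cocycles, as conjectured by Viana, and Freijo and Marin \cite{FM} relaxed the condition to a non-uniform one. Duarte, Klein and Poletti \cite{DKP} obtained H\"older continuity near typical fiber bunched cocycles of any size. The large deviation results for Schr\"odinger operators in \cite{BS,ADZ} likewise concern small or locally constant potentials. In the $C^0$ topology, Viana and Yang \cite{VY} found continuity points over expanding maps that are not uniformly hyperbolic.

Without fiber bunching, continuity can fail for H\"older cocycles over a shift \cite{BV,Bu}. To our knowledge it was open whether analyticity restores it, even for $\mathrm{SL}(2,\mathbb{R})$ cocycles over the doubling map. Theorem \ref{thm_main} answers this for expanding maps, in every dimension and in the presence of singularities. It does not cover invertible hyperbolic maps, or cocycles with $\det B\equiv0$.

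The idea we take from \cite{JM} is that the {\L}ojasiewicz inequality for a holomorphic function holds with constants that survive perturbation, and that this makes a large deviation bound uniform in the cocycle. In \cite{JM} the function is $\det B$, and the deviation bound itself comes from almost invariance under the rotation. That mechanism is not available here, because $B_n$ oscillates on a scale exponentially small in $n$.

We apply the {\L}ojasiewicz inequality instead to wedge products of columns of $B_n$, taken along independent inverse branches of $T$. This produces a family of subspaces $V(y)$ with two properties, both valid off a very small set. The family is invariant to high accuracy, and typical branches span it. The first property excludes the rare exchanges of fast and slow directions behind Kifer's example of discontinuity \cite{Ki}. The second gives a vector that has stopped growing a fixed chance to start again.

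The alternative between an invariant subspace and non-degeneracy goes back to Furstenberg and Kifer \cite{FK}. Duarte and Klein \cite{DK2} used a scale-dependent form of it for random $2\times2$ matrices. The passage from large deviations to continuity is the avalanche principle of \cite{GS1}, and the reduction to a simple top exponent is as in \cite{AJS}.

Sec.~\ref{sec_loj} contains the {\L}ojasiewicz inequality and its consequences for products along inverse branches. The uniform large deviation bound is proved in Sec.~\ref{sec_ldb}, and Theorem \ref{thm_main} is deduced in Sec.~\ref{sec_proof}. Two further statements are collected in Sec.~\ref{sec_rem}.

\section{Transversality along inverse branches} \label{sec_loj}

We first describe the base by its inverse branches. Replacing $T$ by an iterate, and $B$ by the corresponding product on a narrower strip, multiplies all exponents by the same integer. So we may assume that $T$ itself expands the Euclidean metric.

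Let $b\geq2$ be the number of preimages of a point. Inverting a lift of $T$ gives analytic maps $h_1,\dots,h_b$ of $\mathbb{R}^k$ such that the points $h_i(y)$ project to the preimages of $y$. On a complex strip they are holomorphic and contract by a factor $\theta<1$. Fix a closed ball $X\subset\mathbb{R}^k$ about $0$ which covers $\T^k$ and satisfies $h_i(X)\subset X$ for all $i$. Let $\Omega\subset\mathbb{C}^k$ be its $\delta_0$-neighborhood, where $\delta_0<\delta$ is small. Then $h_i(\Omega)\subset\Omega$.

By \cite{W} there is a H\"older function $g>0$ on $\T^k$, with $\sum_{Tx=y}g(x)=1$, such that $\mu$ is the unique stationary measure of the Markov chain that jumps from $y$ to $x\in T^{-1}y$ with probability $g(x)$. Lift the chain to $X$, so that it jumps from $y$ to $h_i(y)$, and let $\nu$ be a stationary measure of the lift. It projects to $\mu$.

If $k>1$, then $\nu$ has bounded density. If $k=1$, then $T^n$ is injective on an interval $J$ for $n\leq c\log(1/\abs{J})$, whence $\mu(J)\leq(\max g)^n$. Thus, for some $\sigma\in(0,1)$,
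\begin{equation} \label{eq_frostman}
\sup_{\zeta\in\mathbb{C}}\int\abs{x-\zeta}^{-\sigma}\,\ud\nu(x)<\infty\qquad(k=1).
\end{equation}

For a word $\omega=i_1\dots i_n$ and $y_0=y$, put $y_j=h_{i_j}(y_{j-1})$ and $h_\omega y=y_n$, and define
\[
P_y(\omega)=\prod_{j=1}^n g(y_j),\qquad G^\omega(y)=B(y_1)\cdots B(y_n),\qquad M_\omega=\sup_X\norm{G^\omega}.
\]
Then $G^\omega(y)=B_n(y_n)$, and $G^{\alpha\xi}(y)=G^\alpha(y)G^\xi(h_\alpha y)$ for the concatenation of two words. Since $g$ is H\"older and the branches contract,
\begin{equation} \label{eq_distortion}
P_y(\omega)\leq CP_{y'}(\omega)\qquad\text{for all } y,y'\in X\text{ and all }\omega .
\end{equation}
We write $\mathbb{P}$ and $\mathbb{E}$ for the law of the stationary chain and its expectation. Under $\mathbb{P}$, the matrix $G^\omega(y)$ is distributed as $B_n$ is under $\mu$.

The next lemma is the form of the uniform {\L}ojasiewicz inequality \cite[Sec.~2]{JM} that we need. Its point is that the constants depend on the function only through the number $D$.

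\begin{lemma} \label{lem_loj}
Let $F\not\equiv0$ be a bounded holomorphic map from $\Omega$ to a finite-dimensional normed space, with $\sup_\Omega\norm{F}\leq e^D\sup_X\norm{F}$ and $D\geq1$. Then, for all $s>0$ and $0<\rho<\rho_0$,
\begin{gather}
\nu\big\{\norm{F}<e^{-Ds}\sup\nolimits_\Omega\norm{F}\big\}\leq Ce^{-cs},\label{eq_loj1}\\
\int\log\frac{\sup_{\abs{z-x}\leq\rho}\norm{F(z)}}{\norm{F(x)}}\,\ud\nu(x)\leq CD\rho^\sigma .\label{eq_loj2}
\end{gather}
The positive constants $c,C,\sigma,\rho_0$ do not depend on $F$ or $D$.
\end{lemma}

\begin{proof}
The function $u=D^{-1}\log(\norm{F}/\sup_\Omega\norm{F})$ is plurisubharmonic, with $u\leq0$ and $\sup_Xu\geq-1$.

Let $k=1$. The Riesz representation with bounds \cite[Lemma 2.2]{GS2} gives, on a fixed smaller neighborhood of $X$,
\[
u(z)=\int\log\abs{z-\zeta}\,\ud\mathfrak{m}(\zeta)+H(z).
\]
Here $\mathfrak{m}\geq0$ is carried by $\Omega$ and has mass at most $C$, and $\abs{H}+\abs{\nabla H}\leq C$. Jensen's inequality and \eqref{eq_frostman} give $\int e^{-cu}\,\ud\nu\leq C$, which implies \eqref{eq_loj1}. Moreover,
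\[
\sup_{\abs{z-x}\leq\rho}u(z)-u(x)\leq C\rho+\int\log\Big(1+\frac{\rho}{\abs{x-\zeta}}\Big)\ud\mathfrak{m}(\zeta).
\]
Since $\log(1+s)\leq s^\sigma/\sigma$, this and \eqref{eq_frostman} give \eqref{eq_loj2}. The argument applies to any nonpositive subharmonic function. For Lebesgue measure its constants depend only on the width of the neighborhood and on an upper bound for the length of the interval.

Let $k>1$. It suffices to treat Lebesgue measure. Let $X'$ be the real $\delta_0/2$-neighborhood of $X$. Apply the case $k=1$ to the chords of $X'$ through a point where $u\geq-1$, and integrate in polar coordinates. This gives $\int_{X'}e^{-cu}\,\ud x\leq C$, and so \eqref{eq_loj1}.

For \eqref{eq_loj2}, cover $X$ by small cubes contained in $X'$. Let $u_j$ be the supremum of $u$ over complex displacements of size at most $\rho$ in each of the first $j$ coordinates. It is plurisubharmonic, and $u\leq u_j\leq0$. On a segment of a cube in the $j$th direction, the case $k=1$ applied to a multiple of $u_{j-1}$ gives $\int(u_j-u_{j-1})\,\ud x_j\leq C\rho^\sigma\int\abs{u}\,\ud x_j$. Integrate in the other variables and sum over $j$.
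\end{proof}

From now on fix $A\in\mathcal{D}$ and a neighborhood $\mathcal{U}_0$ of $A$ on which $\sup_\Omega\norm{B}\leq C$ and $\sup_X\abs{\det B}\geq1/C$. All estimates are uniform over $B\in\mathcal{U}_0$. By \eqref{eq_loj1},
\begin{equation} \label{eq_det}
\int\abs{\det B}^{-c}\,\ud\nu\leq C .
\end{equation}
Since $\abs{\det B_n}^{1/d}\leq\norm{B_n}\leq C^n$, it follows that
\begin{equation} \label{eq_L2}
\big\lVert n^{-1}\log\norm{B_n}\big\rVert_{L^2(\mu)}\leq C\qquad\text{for all } n .
\end{equation}
In particular each $L_n$ is continuous on $\mathcal{D}$, and $L$ is upper semicontinuous.

\begin{lemma} \label{lem_inverse}
For words of length $n$, $\mathbb{P}\{\norm{G^\omega(y)^{-1}}>e^{Cn}\}\leq Ce^{-c\sqrt n}$.
\end{lemma}

\begin{proof}
Let $j=\lceil\sqrt n\,\rceil$ and $f=\log^+\big(1/\max(\abs{\det B},\theta^j)\big)$. For a word $\alpha$ of length $j$, the oscillation of $f\circ h_\alpha$ on $X$ is at most $C$. Hence \eqref{eq_distortion} and \eqref{eq_det} give
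\[
\mathbb{E}\big[e^{cf(y_{i+j})}\,\big\vert\,y_i\big]\leq C\int e^{cf}\,\ud\nu\leq C .
\]
Split $\{1,\dots,n\}$ into residue classes modulo $j$. Each has at most $j$ elements. So the sum of $f(y_i)$ over a class exceeds $C'j$ with probability at most $e^{-j}$, if $C'$ is large. By \eqref{eq_det}, the probability that $\abs{\det B(y_i)}<\theta^j$ for some $i\leq n$ is at most $Cn\theta^{cj}$. Outside these events $\abs{\det G^\omega(y)}\geq e^{-C'j^2}$. Finally, $\norm{G^{-1}}\leq\norm{G}^{d-1}/\abs{\det G}$.
\end{proof}

For $F=G^\omega$ the obvious value of $D$ in Lemma \ref{lem_loj} is of order $n$, which is too large to be of use. For most words one can do much better.

\begin{lemma} \label{lem_complexity}
For words of length $n\geq2$,
\[
\mathbb{E}\,\log\frac{\sup_\Omega\norm{G^\omega}}{\norm{G^\omega(y)}}\leq C\log n .
\]
\end{lemma}

\begin{proof}
Let $j=\lceil C'\log n\rceil$, with $C'$ large. If $j\geq n$, use \eqref{eq_L2}. Otherwise write $\omega=\alpha\xi$ with $\alpha$ of length $j$, and put $x=h_\alpha y$. The set $h_\alpha\Omega$ lies within distance $C\theta^j$ of $x$. So the logarithm in the statement is at most
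\[
Cj+\log\frac1{\abs{\det G^\alpha(y)}}+\log\frac{\sup_{\abs{z-x}\leq C\theta^j}\norm{G^\xi(z)}}{\norm{G^\xi(x)}} .
\]
The first two terms have mean at most $Cj$, by \eqref{eq_det}. The law of $(x,\xi)$ is at most $C\,\nu\otimes P_0$, by \eqref{eq_distortion}. Apply \eqref{eq_loj2} to $G^\xi$ with $D=1+\log(\sup_\Omega\norm{G^\xi}/M_\xi)$. This $D$ has mean at most $Cn$, by \eqref{eq_L2}. So the last term has mean at most $Cn\theta^{\sigma j}\leq C$.
\end{proof}

We close the section with the avalanche principle \cite{GS1}, in a version whose one-step form will also be used. Here and below $s$ denotes a row vector.

\begin{lemma} \label{lem_AP}
Let $0<\chi\leq1$ and $\kappa\leq c\chi^2$, with $c$ small.
\begin{itemize}
\item[(i)] Suppose that $\norm{\Lambda^2R}\leq\kappa\norm{R}^2$, $\norm{RR'}\geq\chi\norm{R}\norm{R'}>0$ and $\abs{sR}\geq\frac\chi2\abs{s}\norm{R}>0$. Then
\[
\frac{\abs{sRR'}}{\abs{sR}}=\big(1+O(\kappa/\chi^2)\big)\frac{\norm{RR'}}{\norm{R}} .
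\]
\item[(ii)] If each pair $(R_i,R_{i+1})$, $1\leq i<n$, satisfies the first two conditions, then
\[
\log\norm{R_1\cdots R_n}=\sum_{i=1}^{n-1}\log\norm{R_iR_{i+1}}-\sum_{i=2}^{n-1}\log\norm{R_i}+O(1+n\kappa/\chi^2).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Write $R=\norm{R}(uw+E)$ with a unit column $u$, a unit row $w$ and $\norm{E}\leq\kappa$. Then $sR/\abs{sR}=zw+O(\kappa/\chi)$ with $\abs{z}=1$. So both ratios in (i) equal $\abs{wR'}+O(\kappa/\chi)\norm{R'}$. The second ratio is at least $\chi\norm{R'}$, and (i) follows.

The conclusion of (i) implies $\abs{sRR'}\geq\frac\chi2\abs{sR}\norm{R'}$, so it can be iterated. This gives (ii) with $\abs{sR_1\cdots R_n}$ on the left, for every unit row with $\abs{sR_1}\geq\frac12\norm{R_1}$. These rows contain a basis of bounded condition number, which gives (ii).
\end{proof}

\section{Uniform large deviation bound} \label{sec_ldb}

In this section the top exponent of $A$ is assumed to be simple. Multiplying by a constant, we arrange that
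\[
L(A)=0,\qquad L(\Lambda^2A)\leq-2\gamma<0,\qquad\text{and we put}\quad\beta=\gamma/50 .
\]
If $d=1$, then $\Lambda^2A=0$ and any $\gamma>0$ will do. For $m$ a power of two, let $t=t(m)$ be the largest power of two with $t^{5d+3}\leq\sqrt m$.

\begin{theorem}[Uniform large deviation bound] \label{thm_LDB}
There are $\varepsilon,c,m_0>0$ and a neighborhood $\mathcal{U}$ of $A$ with the following property. Let $B\in\mathcal{U}$, let $m\geq m_0$ be a power of two, and suppose that $L_m(B)\geq-\varepsilon$. Then there is a power of two $N\in[t,\sqrt m\,]$ such that, for $n=N$ and $n=2N$,
\begin{equation} \label{eq_LDB}
e^{-6\beta n}\leq\norm{B_n(x)}\leq e^{\beta n},\qquad\norm{\Lambda^2B_n(x)}\leq e^{-\gamma n}
\end{equation}
for all $x$ outside a set of $\mu$-measure at most $e^{-ct}$.
\end{theorem}

\begin{proof}
We use a small parameter $\eta\in(0,1)$, to be fixed at the end, and set
\[
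q_1=\tfrac12,\qquad q_{r+1}=\eta q_r^2,\qquad\varepsilon=\beta\eta q_d .
\]
In this proof the constants $C$ do not depend on $\eta$, whereas $c$, $m_0$ and $\mathcal{U}$ may. We always take $m$ large, and $o(1)$ refers to $m\to\infty$, uniformly in $B$.

The upper bounds in \eqref{eq_LDB} come from subadditivity.

\begin{lemma} \label{lem_upper}
There are $n_0$ and a neighborhood $\mathcal{U}\subset\mathcal{U}_0$ of $A$ such that, for $B\in\mathcal{U}$ and $n\geq n_0$, we have $L_n(B)\leq\varepsilon$ and
\[
M_\omega\leq e^{\varepsilon n},\qquad\sup_X\norm{\Lambda^2G^\omega}\leq e^{-\gamma n}
\]
for all words $\omega$ of length $n$ outside a set whose $P_y$-probability is at most $e^{-cn}$ for every $y\in X$.
\end{lemma}

\begin{proof}
Choose $j$ and $C'$ so that the Lipschitz function $f=\max(j^{-1}\log\norm{A_j},-C')$ has $\int f\,\ud\mu\leq\varepsilon/8$. For $B$ near $A$ we have $j^{-1}\log\norm{B_j}\leq f+\varepsilon/8$ everywhere. Cut $B_n$ into blocks of length $j$, and average over the $j$ ways of placing the cuts. This gives
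\[
\log\norm{G^\omega(y)}\leq\sum_{i=1}^nf(y_i)+\varepsilon n/8+O(1).
\]
The sum changes by $O(1)$ as $y$ ranges over $X$. Birkhoff averages of a H\"older function deviate from the mean by a fixed amount only with exponentially small $\mu$-probability \cite{Y}. Together with \eqref{eq_distortion}, this gives $M_\omega\leq e^{\varepsilon n/2}$ off an exponentially small set of words, and hence also $L_n(B)\leq\varepsilon$. The same argument applies to $\Lambda^2B$.
\end{proof}

The lower bound rests on the next proposition.

\begin{prop} \label{prop_V}
If $\eta$ is small, there are $r\in\{1,\dots,d\}$, a measurable family of $r$-dimensional subspaces $V(y)\subset\mathbb{C}^d$ with orthogonal projections $\Pi(y)$, and a set $X_*\subset X$ with $\nu(X\setminus X_*)\leq e^{-ct}$, such that the following holds for $\ell=t^{5r+2}$ and all $y\in X_*$.
\begin{itemize}
\item[(i)] If $h_iy\in X_*$, then $\norm{(1-\Pi(y))B(h_iy)\Pi(h_iy)}\leq\exp(-t^3\ell/4)$.
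\item[(ii)] For every row $s=s\Pi(y)$, the words $\alpha$ of length $\ell$ with
\[
\abs{sG^\alpha(y)\Pi(h_\alpha y)}\geq e^{-2\beta\ell}\abs{s}
\]
have $P_y$-probability at least $q_r/C$.
\item[(iii)] The words $\alpha$ of length $2\ell$ with $\norm{G^\alpha(y)\Pi(h_\alpha y)}<e^{-2\beta\ell}$ have $P_y$-probability at most $C\eta q_r$.
\end{itemize}
\end{prop}

\begin{proof}
Call a word \emph{long} if its length lies in $(m/4,m/2]$. Let $\bP_y$ be the law of a long word whose length is uniformly distributed and whose letters are drawn from $P_y$. Put $\bP=\bP_0$ and $U_\omega=G^\omega/M_\omega$. Call $\omega$ \emph{regular} if it is long and $\sup_\Omega\norm{U_\omega}\leq e^t$. By Lemma \ref{lem_complexity} and Markov's inequality, regular words have $\bP$-probability $1-o(1)$.

\emph{Step 1: the subspaces.} For an $r$-tuple of words $\bxi=(\xi_1,\dots,\xi_r)$, let
\[
W_{\bxi}(y)=\max\abs{u_1\wedge\dots\wedge u_r},
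\]
where $u_j$ ranges over the columns of $U_{\xi_j}(y)$. Put $K_r=t^{5r}$. Let $\mathcal{S}_r$ be the set of $r$-tuples of regular words with $\sup_XW_{\bxi}\geq e^{-K_r}$. Then $\bP(\mathcal{S}_1)\geq q_1$, while $\mathcal{S}_{d+1}$ is empty. Fix the largest $r$ with $\bP^{\otimes r}(\mathcal{S}_r)\geq q_r$, and set
\[
K=tK_r=\ell/t,\qquad\rho=e^{-K_{r+1}/2}=e^{-t^3\ell/2}.
\]

Since $\bP^{\otimes(r+1)}(\mathcal{S}_{r+1})<q_{r+1}$, Fubini's theorem provides $\bxi^0\in\mathcal{S}_r$ such that
\[
\mathcal{V}=\Big\{\xi\text{ regular}:\ \sup_XW_{(\bxi^0,\xi)}<e^{-K_{r+1}}\Big\}
\]
satisfies
\begin{equation} \label{eq_Vwords}
\bP(\mathcal{V})\geq1-q_{r+1}/q_r-o(1)\geq1-2\eta q_r .
\end{equation}
Choose a column $v_j$ of each $U_{\xi^0_j}$ so that $\Phi=\abs{v_1\wedge\dots\wedge v_r}$ has $\sup_X\Phi\geq e^{-K_r}$. Let $X_0=\{y\in X:\Phi(y)\geq e^{-K}\}$. For $y\in X_0$ let $V(y)$ be the span of $v_1(y),\dots,v_r(y)$. Elsewhere let $V(y)$ be a fixed subspace of dimension $r$.

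The distance from a vector $u$ to $V(y)$ is $\abs{v_1\wedge\dots\wedge v_r\wedge u}/\Phi(y)$. Hence
\begin{equation} \label{eq_contained}
\norm{(1-\Pi(y))U_\xi(y)}\leq\rho\qquad\text{for all }\xi\in\mathcal{V},\ y\in X_0 .
\end{equation}
Now apply \eqref{eq_loj1}, with $D=2K_r$, to $\Phi$, to $W_{\bxi}$ for $\bxi\in\mathcal{S}_r$, and to $U_\omega$ for regular $\omega$. Each of them is the norm of a holomorphic map, is at most $e^{dt}$ on $\Omega$, and reaches $e^{-K_r}$ on $X$. We obtain
\begin{equation} \label{eq_small}
\nu(X\setminus X_0),\quad\nu\{W_{\bxi}<e^{-K}\},\quad\nu\{\norm{U_\omega}<e^{-K}\}\ \leq\ e^{-ct}.
\end{equation}

\emph{Step 2: spanning and invariance.} Suppose that $y\in X_0$, $\bxi\in\mathcal{V}^r$ and $W_{\bxi}(y)\geq e^{-K}$. Let $u_1,\dots,u_r$ be columns that realize $W_{\bxi}(y)$. They have norm at most one. By \eqref{eq_contained}, their projections to $V(y)$ have a wedge product of norm at least $e^{-K}/2$. By Cramer's rule, every unit vector $v\in V(y)$ can be written as
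\begin{equation} \label{eq_span}
v=\sum_{j=1}^rc_j\Pi(y)u_j=\sum_{j=1}^rc_ju_j+O(e^K\rho),\qquad\abs{c_j}\leq2e^K .
\end{equation}

Let $\mathcal{V}'$ be the set of $\xi\in\mathcal{V}$ such that $i\xi\in\mathcal{V}$ for every letter $i$. We have $\bP(\xi)\leq C\bP(i\xi)$ unless $\xi$ has length $m/2$. So \eqref{eq_Vwords} gives $\bP(\mathcal{V}')\geq1-C\eta q_r$. For small $\eta$, the set $\mathcal{S}=\mathcal{S}_r\cap(\mathcal{V}')^r$ therefore has
\begin{equation} \label{eq_S}
\bP^{\otimes r}(\mathcal{S})\geq q_r/2 .
\end{equation}
Fix $\bxi^1\in\mathcal{S}$, and let $X_1=\{y\in X_0:W_{\bxi^1}(y)\geq e^{-K}\}$.

Suppose that $y$ and $h_iy$ lie in $X_1$. Expand a unit vector $v\in V(h_iy)$ by \eqref{eq_span}, using $\bxi^1$. Note that
\[
B(h_iy)U_\xi(h_iy)=\frac{M_{i\xi}}{M_\xi}\,U_{i\xi}(y),\qquad M_{i\xi}\leq CM_\xi .
\]
Hence \eqref{eq_contained}, applied to the words $i\xi^1_j$, gives $\abs{(1-\Pi(y))B(h_iy)v}\leq Ce^K\rho\leq\rho^{1/2}$. This is (i), for any choice of $X_*\subset X_1$.

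\emph{Step 3: a short word in front of a long one.} Let $j\in\{\ell,2\ell\}$. Let $\bQ_y$ be the law of the pair $(\alpha,\xi)$, where $\alpha$ has length $j$ and law $P_y$, and $\xi$ has law $\bP_{h_\alpha y}$. The law of $\alpha\xi$ is within $4j/m=o(1)$ of $\bP_y$ in total variation. Call the pair \emph{typical} if
\[
\xi\in\mathcal{V},\qquad\al\xi\text{ is regular},\qquad M_{\alpha\xi}\geq e^{-\beta\ell}M_\xi .
\]
We claim that
\begin{equation} \label{eq_typical}
\bQ_y\{(\alpha,\xi)\text{ is not typical}\}\leq C\eta q_r\qquad\text{for all } y\in X .
\end{equation}
In view of \eqref{eq_Vwords}, only the last condition needs proof. By \eqref{eq_distortion} we may work with the averaged law $\int\bQ_y\,\ud\nu(y)$.

Put $S_n=nL_n(B)$. For $n\leq m$, Lemma \ref{lem_upper} gives $S_n\leq2\varepsilon m$, and subadditivity gives $S_n\geq S_m-S_{m-n}\geq-3\varepsilon m$. This is where the hypothesis $L_m(B)\geq-\varepsilon$ enters. By telescoping,
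\[
\frac4m\sum_{m/4<n\leq m/2}(S_{n+j}-S_n)\geq-20\,\varepsilon j .
\]
By Lemma \ref{lem_complexity}, the mean of $\log M_\omega$ over words of length $n$ lies between $S_n$ and $S_n+C\log n$. Therefore
\[
Z=\varepsilon j-\log(M_{\alpha\xi}/M_\xi)
\]
has mean at most $21\varepsilon j+C\log m\leq C\varepsilon\ell$. Since $M_{\alpha\xi}\leq M_\alpha M_\xi$, we always have $Z\geq-Cj$, and by Lemma \ref{lem_upper} we have $Z\geq0$ with probability at least $1-e^{-cj}$. So $Z>\beta\ell$ has probability at most $C\varepsilon/\beta\leq C\eta q_r$. This proves \eqref{eq_typical}.

Let $(\alpha,\xi)$ be typical, let $h_\alpha y\in X_0$, and let $s$ be a unit row. By \eqref{eq_contained},
\[
\abs{sU_{\alpha\xi}(y)}=\frac{M_\xi}{M_{\alpha\xi}}\abs{sG^\alpha(y)U_\xi(h_\alpha y)}\leq e^{\beta\ell}\Big(\abs{sG^\alpha(y)\Pi(h_\alpha y)}+C^\ell\rho\Big).
\]
Since $K=o(\ell)$, we conclude that
\begin{equation} \label{eq_head}
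\abs{sU_{\alpha\xi}(y)}\geq e^{-2K}\quad\Longrightarrow\quad\abs{sG^\alpha(y)\Pi(h_\alpha y)}\geq e^{-2\beta\ell}.
\end{equation}

\emph{Step 4: the set $X_*$.} Let $X_*$ consist of the points $y\in X_1$ with the following properties, for both values of $j$:
\begin{itemize}
\item[(a)] $\bP^{\otimes r}\{\bxi\in\mathcal{S}:W_{\bxi}(y)<e^{-K}\}\leq1/t$;
\item[(b)] $\bQ_y\{h_\alpha y\notin X_0\}\leq1/t$;
\item[(c)] $\bQ_y\{\alpha\xi\text{ is regular and }\norm{U_{\alpha\xi}(y)}<e^{-K}\}\leq1/t$.
\end{itemize}
By \eqref{eq_small}, \eqref{eq_distortion} and stationarity, each left-hand side has $\nu$-integral at most $Ce^{-ct}$. So $\nu(X\setminus X_*)\leq e^{-ct}$, with a smaller $c$. Assertion (iii) follows from (b), (c), \eqref{eq_typical} and \eqref{eq_head}, with $j=2\ell$.

To prove (ii), let $s=s\Pi(y)$ be a unit row, so that $s^*\in V(y)$. By (a) and \eqref{eq_S}, the expansion \eqref{eq_span} of $s^*$ is available for a set of tuples of probability at least $q_r/4$. Multiplying it by $s$ gives $1=\sum_jc_j\,su_j$. So each of these tuples contains a word $\omega$ with $\abs{sU_\omega(y)}\geq e^{-2K}$. Hence
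\[
\bP\{\omega:\abs{sU_\omega(y)}\geq e^{-2K}\}\geq q_r/(4d).
\]
By \eqref{eq_distortion}, the hypothesis of \eqref{eq_head} thus holds with $\bQ_y$-probability at least $q_r/C$, where $j=\ell$. Remove the pairs excluded by (b) and \eqref{eq_typical}. For small $\eta$ at least half of this probability remains, and (ii) follows.
\end{proof}

We can now prove the lower bound in \eqref{eq_LDB}. Take $N=t\ell=t^{5r+3}$, and let $n\in\{N,2N\}$. Run the stationary chain for $n$ steps, divided into $J=n/\ell\in\{t,2t\}$ blocks. For $0\leq j<J$ put
\[
G_j=B(y_{j\ell+1})\cdots B(y_{(j+1)\ell}),\qquad\Pi_j=\Pi(y_{j\ell}),\qquad R_j=\Pi_jG_j\Pi_{j+1},
\]
where also $\Pi_J=\Pi(y_n)$. Choose measurably a unit row $s_0=s_0\Pi_0$, and let $s_{j+1}=s_jR_j=s_jG_j\Pi_{j+1}$.

By Proposition \ref{prop_V} and Lemma \ref{lem_inverse}, with probability at least $1-e^{-ct}$,
\begin{equation} \label{eq_event}
y_0,\dots,y_n\in X_*\qquad\text{and}\qquad\norm{G_j^{-1}}\leq e^{C\ell}\ \text{ for all } j .
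\end{equation}
On this event, Proposition \ref{prop_V}(i) lets us insert the projections one at a time, from right to left. The total error is at most $nC^n\exp(-t^3\ell/4)$. Thus
\begin{equation} \label{eq_insert}
\norm{G_i\cdots G_j\Pi_{j+1}-R_i\cdots R_j}\leq\exp(-t^3\ell/5)\qquad(0\leq i\leq j<J).
\end{equation}
In particular $R_j$ maps the range of $\Pi_{j+1}$ bijectively onto the range of $\Pi_j$, both being of dimension $r$, and the inverse has norm at most $2e^{C\ell}$. Therefore
\begin{equation} \label{eq_loss}
\abs{s_{j+1}}\geq e^{-C\ell}\abs{s_j}\qquad\text{for all } j .
\end{equation}

Say that block $j$ \emph{succeeds} if $\abs{s_{j+1}}\geq e^{-4\beta\ell}\abs{s_j}$, and that it \emph{fails} otherwise. Call an index $j<J-1$ \emph{clean} if
\[
\norm{G_j},\norm{G_{j+1}}\leq e^{\beta\ell},\qquad\norm{\Lambda^2G_j}\leq e^{-\gamma\ell},\qquad\norm{G_jG_{j+1}\Pi_{j+2}}\geq e^{-2\beta\ell}.
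\]

\begin{lemma} \label{lem_propagate}
On the event \eqref{eq_event}, if block $j$ succeeds and $j$ is clean, then block $j+1$ succeeds.
\end{lemma}

\begin{proof}
By \eqref{eq_insert}, $\norm{R_jR_{j+1}}\geq\frac12e^{-2\beta\ell}$, and so $\norm{R_j}\geq\frac12e^{-3\beta\ell}$. Hence Lemma \ref{lem_AP}(i) applies to $s_j$, $R_j$ and $R_{j+1}$, with $\chi=e^{-5\beta\ell}$ and $\kappa=4e^{(6\beta-\gamma)\ell}$. It gives $\abs{s_{j+2}}\geq\frac14e^{-3\beta\ell}\abs{s_{j+1}}$.
\end{proof}

It remains to count the failures. Let $n_{\mathrm f}$ be their number. Let $n_{\mathrm r}$ be the number of recoveries, that is, of failures followed at once by a success. Let $n_{\mathrm u}$ be the number of indices that are not clean.

Condition on the chain up to time $j\ell$, and suppose that $y_{j\ell}\in X_*$. By Proposition \ref{prop_V}(ii), block $j$ succeeds with conditional probability at least $q_r/C$. By Proposition \ref{prop_V}(iii) and Lemma \ref{lem_upper}, the index $j$ is unclean with conditional probability at most $C\eta q_r$.

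Multiply the indicator of a recovery at block $j$, and that of $j$ being unclean, by the indicator of $y_{j\ell}\in X_*$. Subtract the conditional means and apply Azuma's inequality. For the unclean indices, treat even and odd $j$ separately. We find that, on the event \eqref{eq_event} and outside a further event of probability $e^{-ct}$,
\[
n_{\mathrm r}\geq\frac{q_r}{C}(n_{\mathrm f}-1)-\eta q_rJ,\qquad n_{\mathrm u}\leq C\eta q_rJ .
\]
Between two recoveries there is a success followed by a failure. So Lemma \ref{lem_propagate} gives $n_{\mathrm r}\leq n_{\mathrm u}+1$. The factor $q_r$ cancels, and we obtain $n_{\mathrm f}\leq C\eta J$. By \eqref{eq_loss},
\[
\log\abs{s_J}\geq-4\beta\ell J-C\ell\,n_{\mathrm f}\geq-(4\beta+C\eta)\,n .
\]
Now fix $\eta$ so small that Proposition \ref{prop_V} holds and $C\eta\leq\beta$. By \eqref{eq_insert},
\[
\norm{G_0\cdots G_{J-1}}\geq e^{-5\beta n}-\exp(-t^3\ell/5)\geq e^{-6\beta n}.
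\]
The product on the left is distributed as $B_n$. Together with Lemma \ref{lem_upper}, this proves Theorem \ref{thm_LDB}.
\end{proof}

\section{Proof of the main theorem} \label{sec_proof}

We begin with the case of a simple top exponent, keeping the notation of Sec.~\ref{sec_ldb}. Let $B$, $m$ and $N$ be as in Theorem \ref{thm_LDB}, and let $n$ be a power of two with $m\leq n\leq e^{ct/2}$. Cut $B_n$ into $n/N$ blocks of length $N$. Outside a set of measure $2e^{-ct/2}$, all blocks and all products of two adjacent blocks satisfy \eqref{eq_LDB}. There Lemma \ref{lem_AP}(ii) applies, with
\[
\chi=e^{-14\beta N},\qquad\kappa=e^{(12\beta-\gamma)N},\qquad\kappa/\chi^2=e^{-10\beta N}.
\]
Divide its conclusion by $n$ and integrate, using \eqref{eq_L2} and the Cauchy--Schwarz inequality on the exceptional set. The result is
\begin{equation} \label{eq_threescale}
\abs{L_n(B)-2L_{2N}(B)+L_N(B)}\leq C\big(N/n+e^{-c't}\big)
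\end{equation}
for some $c'>0$. Taking $n=m$ and $n=2m$, and recalling that $N\leq\sqrt m$, we get
\begin{equation} \label{eq_step}
L_m(B)\geq-\varepsilon\quad\Longrightarrow\quad L_{2m}(B)\geq L_m(B)-Cm^{-1/2}.
\end{equation}

Fix a power of two $m_1\geq m_0$ so large that the errors in \eqref{eq_step}, summed over all powers of two $m\geq m_1$, total at most $\varepsilon/2$. We have $L_{m_1}(A)\geq L(A)=0$. So we can shrink $\mathcal{U}$ until $L_{m_1}\geq-\varepsilon/2$ on it. By induction, $L_m(B)\geq-\varepsilon$ for all $B\in\mathcal{U}$ and all powers of two $m\geq m_1$. Summing \eqref{eq_step} then gives
\begin{equation} \label{eq_rate}
0\leq L_m(B)-L(B)\leq Cm^{-1/2}.
\end{equation}
Thus, on $\mathcal{U}$, the function $L$ is a uniform limit of continuous functions.

For the modulus, let $B\neq B'$ in $\mathcal{U}$ be close, and let $m$ be the largest power of two with $\norm{B-B'}_\delta\leq e^{-m}$. Let $N$ be the scale that Theorem \ref{thm_LDB} assigns to $B$ and $m$. Since $N\leq\sqrt m$, the iterates of $B$ and $B'$ of length $N$ or $2N$ differ by at most $e^{-m/2}$. So $B'$ satisfies \eqref{eq_LDB} on the same set as $B$, up to a factor $2$.

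This has two consequences. First, \eqref{eq_threescale} holds for $B'$ with the same $N$. Second, by \eqref{eq_L2}, the values of $L_N$ at $B$ and $B'$ differ by at most $Ce^{-c't}$, and likewise for $L_{2N}$. Now take for $n$ the largest power of two below $e^{ct/2}$, and use \eqref{eq_rate} at scale $n$. We obtain
\[
\abs{L(B)-L(B')}\leq Ce^{-c''t},\qquad t\geq\tfrac12\,m^{1/(10d+6)} .
\]
This proves Theorem \ref{thm_main}(ii) for $j=1$.

For general $j$, apply this to $\Lambda^jA$. Its determinant is a power of $\det A$. Its top exponent is simple when $\lambda_j(A)>\lambda_{j+1}(A)$, and it is scalar when $j=d$. Since $B\mapsto\Lambda^jB$ is locally Lipschitz, (ii) follows.

To prove (i), put $\Sigma_j(B)=L(\Lambda^jB)$ and $\Sigma_0=0$. Each $\Sigma_j$ is upper semicontinuous, and $j\mapsto\Sigma_j(B)$ is concave. Given $A\in\mathcal{D}$, call $j$ a break if $j\in\{0,d\}$ or $\lambda_j(A)>\lambda_{j+1}(A)$. By (ii), $\Sigma_j$ is continuous at $A$ for every break $j$. If $j$ lies between consecutive breaks $j_1<j_2$, then
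\[
\Sigma_j(B)\geq\frac{j_2-j}{j_2-j_1}\,\Sigma_{j_1}(B)+\frac{j-j_1}{j_2-j_1}\,\Sigma_{j_2}(B),
\]
with equality at $B=A$. So $\Sigma_j$ is also lower semicontinuous at $A$. Hence every $\lambda_j=\Sigma_j-\Sigma_{j-1}$ is continuous at $A$. \qed

\section{Concluding remarks} \label{sec_rem}

On the circle the measure may be varied together with the cocycle. Let $\mathcal{G}$ be a set of weights $g$, normalized as in Sec.~\ref{sec_loj}, whose logarithms are bounded in some H\"older norm. Give $\mathcal{G}$ the topology of uniform convergence.

\begin{theorem} \label{thm_joint}
For $k=1$, all Lyapunov exponents are jointly continuous on $\mathcal{G}\times\mathcal{D}$.
\end{theorem}

\begin{proof}
The constants in \eqref{eq_frostman} and \eqref{eq_distortion}, and the lower bound for $g$, are uniform over $\mathcal{G}$. Hence so are all estimates of Sec.~\ref{sec_loj}. The stationary measure is unique, so it depends weakly continuously on $g$. With \eqref{eq_L2}, this makes each $L_n$ jointly continuous.

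If $g'$ is close to $g$, the probability of each word of length $n$ changes by a factor at most $e^{cn/2}$, with $c$ as in Lemma \ref{lem_upper}. So that lemma holds, with a smaller $c$, for all weights near $g$. The remainder of the proof uses nothing else about the measure. Thus \eqref{eq_rate} holds on a neighborhood of $(g,A)$ when the top exponent is simple, and we conclude as in Sec.~\ref{sec_proof}.
\end{proof}

We return to the operators \eqref{eq_jacobi}. Their Lyapunov exponent is
\[
\mathcal{L}(E;a,v)=L(A^E)-\int\log\abs{a}\,\ud\mu .
\]

\begin{coro}
The function $\mathcal{L}$ is jointly continuous in $E\in\mathbb{C}$ and $a,v\in\mathcal{C}^\omega_\delta(\T^k,\mathbb{C})$, $a\not\equiv0$. Near every point where it is positive, it has the modulus of continuity of Theorem \ref{thm_main}(ii).
\end{coro}

\begin{proof}
On a narrower strip, the matrix \eqref{eq_transfer} is a Lipschitz function of $(E,a,v)$, and $\det A^E(x)=a(Tx)\overline{a}(x)\not\equiv0$. Moreover, $\lambda_1(A^E)-\lambda_2(A^E)=2\mathcal{L}$. Apply Theorem \ref{thm_main} to $A^E$ and to the scalar cocycle $a$.
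\end{proof}

\begin{remark}
Expansion was used in an essential way: choosing an inverse branch does not change the matrices already multiplied. Over an invertible hyperbolic map this is no longer true, and the row $s$ in Proposition \ref{prop_V}(ii) would depend on the word $\alpha$. We leave that case open.
\end{remark}

\end{document}
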